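\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,mathtools}
\usepackage{hyperref}

\newtheorem{Theorem}{Theorem}
\numberwithin{Theorem}{section}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{Remark}[Theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathcal E}
\newcommand{\Ha}{\mathcal H^{n-1}}
\newcommand{\eee}{\varepsilon}
\DeclareMathOperator{\dive}{div}

\subjclass[2020]{Primary 49Q20, 49Q10; Secondary 49K40, 31B15.}
\keywords{Liquid drop model, fractional perimeter, quantitative isoperimetric inequality, Riesz energy, spherical shells.}

\begin{document}
\title{Hollow minimizers in the liquid drop model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We disprove the generalized liquid drop conjecture: in high dimension, the sum of the perimeter and of a Riesz energy has volume-constrained minimizers which are not balls. This happens for the Coulomb energy in every dimension $n\ge15$. For $n$ large it also happens for all Riesz exponents $\alpha\ge100\log n$, both for the classical and for the fractional perimeter. For the classical perimeter and $\alpha(n-\alpha)\ge Kn\log n$, we identify the minimizers on both sides of the transition: they are balls up to an explicit threshold, and spherical shells in a wide range beyond it. The main tool is a strong form of the quantitative isoperimetric inequality with polynomial dependence on the dimension.
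\end{abstract}

\maketitle

\section{Introduction and main results}

\subsection{Background: strong isoperimetric inequalities and liquid drops}
Let $n\ge2$, let $B$ be the unit ball of $\R^n$, and let $\omega_n=|B|$. Fusco and Julin \cite{FJ} strengthened the sharp quantitative isoperimetric inequality of \cite{FuMP} by showing that the deficit controls the oscillation of the normal. By the divergence theorem, their result amounts to the following: if $|E|=\omega_n$, there is $y\in\R^n$ such that
\begin{equation}\label{FJ}
\int_{E\Delta B(y)}\Big|1-\frac1{|x-y|}\Big|\,dx\le C(n)\big(P(E)-P(B)\big),
\end{equation}
where $P$ is the perimeter. See \cite{HL} for a recent proof by calibration. Cinti, Merlino and Ruffini \cite{CMR} obtained the analogous estimate for the fractional perimeter
\[
P_s(E):=\int_E\int_{E^c}\frac{dx\,dy}{|x-y|^{n+s}},\qquad 0<s<1.
\]
Their proof treats the inequality as a rigidity statement: the ball remains the only minimizer when a small repulsive term is added to $P_s$.

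The model case of such a competition is Gamow's liquid drop. Set $P_1:=P$, fix $s\in(0,1]$ and $\alpha\in(0,n)$, and write
\[
p:=n-\alpha,\qquad I(E,F):=\int_E\int_F\frac{dx\,dy}{|x-y|^\alpha},\qquad V(E):=I(E,E).
\]
For $\gamma>0$ the problem is
\begin{equation}\label{prob}
\min_{|E|=\omega_n}\big\{\E_\gamma(E):=P_s(E)+\gamma V(E)\big\}.
\end{equation}
By scaling, this is the same as minimizing $P_s+V$ among sets of volume $\omega_n\gamma^{n/(p+s)}$.

For small $\gamma$ the ball is the only minimizer. Julin \cite{J} deduced this from \eqref{FJ} in the Coulomb case $s=1$, $\alpha=n-2$. Other exponents were treated in \cite{KM,BC}, and the full range of $s$ and $\alpha$ in \cite{F2M3}. For large $\gamma$, $s=1$ and $\alpha\le2$, there are no minimizers \cite{KM,LO,FN}.

The central question is how far the rigidity of the ball extends. One ball and two infinitely distant balls of half the volume have the same energy at
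\begin{equation}\label{gammastar}
\gamma_*:=c_*\frac{P_s(B)}{V(B)},\qquad c_*:=\frac{2^{s/n}-1}{1-2^{-p/n}}.
\end{equation}
The \emph{liquid drop conjecture} asserts that the ball is the only minimizer for $\gamma\le\gamma_*$, and that there is no minimizer for $\gamma>\gamma_*$. For $s=1$, $n=3$, $\alpha=1$ it goes back to \cite{CP}, and a proof in that case was recently given by Chodosh and Gianocca \cite{CG}. For $s=1$ and arbitrary $n$ and $\alpha$, it is known as the generalized conjecture, see \cite{FN,BMP}.

Several results support the generalized conjecture. It holds for small $\alpha$ \cite{BC}, and minimizers exist for all $\gamma\le\gamma_*$ \cite{FN}. Bronsard, Merlet and Pegon \cite{BMP} found non-spherical minimizers for screened kernels by comparing balls with cylinders, but for Riesz kernels their comparison favours the ball. We know of no earlier example of a minimizer of \eqref{prob} which is not a ball.

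\subsection{Main results}
Our first result shows that both halves of the conjecture fail in high dimension.

\begin{Theorem}\label{thm:main}
Assume one of the following:
\begin{itemize}
\item[(i)] $s=1$, $\alpha=n-2$ and $n\ge15$;
\item[(ii)] $s\in(0,1]$, $100\log n\le\alpha<n$ and $n\ge n_0(s)$, for a suitable $n_0(s)$.
\end{itemize}
Then there are $0<\gamma_-<\gamma_*<\gamma_+$ such that, for every $\gamma\in(\gamma_-,\gamma_+)$, problem \eqref{prob} has a minimizer and no minimizer is a ball.
\end{Theorem}

The ball is beaten by the spherical shells of volume $\omega_n$,
\[
S_r:=(1-r^n)^{-1/n}\,(B\setminus B_r),\qquad 0<r<1 .
\]
Such shapes have long been considered in nuclear physics under the name of bubble nuclei \cite{SB,W}. Our second result shows that they are the true minimizers and locates the transition exactly. We set
\[
\kappa:=\frac{\alpha p}{n},\qquad\text{so that}\qquad \tfrac12\min\{\alpha,p\}\le\kappa\le\min\{\alpha,p\}.
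\]

\begin{Theorem}\label{thm:shell}
There are absolute constants $K,c>0$ with the following property. Let $s=1$ and $\kappa\ge K\log n$, and define
\begin{equation}\label{gamma12}
\gamma_1:=\min_{0<r<1}\frac{P(S_r)-P(B)}{V(B)-V(S_r)},\qquad \gamma_2:=\frac{p}{n\omega_n}\,e^{c\kappa}.
\end{equation}
Then $\gamma_1<\gamma_2<\gamma_*$, and \eqref{prob} has minimizers for all $\gamma\le\gamma_2$. Up to translations and null sets:
\begin{itemize}
\item[(i)] if $\gamma<\gamma_1$, the only minimizer is $B$;
\item[(ii)] if $\gamma=\gamma_1$, the minimizers are $B$ and the shells attaining the minimum in \eqref{gamma12};
\item[(iii)] if $\gamma_1<\gamma\le\gamma_2$, every minimizer is a shell $S_r$ with $0<r\le1/5$.
\end{itemize}
Moreover, as $n\to\infty$, uniformly in the admissible $\alpha$, the threshold and the optimal radii in \textup{(ii)} satisfy
\begin{equation}\label{asy}
\gamma_1=(1+o(1))\,\frac{p\sqrt{e\kappa}}{2\omega_n},\qquad r=\frac{1+o(1)}{\sqrt\kappa}.
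\end{equation}
\end{Theorem}

Thus the ball loses its minimality through the sudden opening of a cavity, long before splitting becomes favourable.

The mechanism is the following. In high dimension almost all the volume of $B$ lies near $\partial B$, where the potential $v$ of $B$ is much smaller than at the origin. Take $s=1$, remove $B_r$ and restore the volume. Per unit of removed volume, this costs about $n/r+n$ in perimeter and saves about $2\gamma v(r)$. This comparison gives Theorem \ref{thm:main}.

The cavity has relative volume $r^n$, so identifying the minimizers requires exact inequalities rather than approximations. Compactness arguments are of no use either, because the constants must be followed as $n\to\infty$. We first prove \eqref{FJ} with $C(n)=C_0n$. Combined with Julin's linearization of $V$ \cite{J}, this shows that a set can beat the ball only by leaving a hole near its center. A differential inequality then shows that every minimizer contains a whole annulus. Hence it has the form $\Omega\setminus F$, with $F$ well inside $\Omega$, and we can replace $\Omega$ and $F$ separately by balls.

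The classification is proved only for the classical perimeter and in the stated range of $\kappa$ and $\gamma$. In the Coulomb and fractional cases we show that the minimizers are not balls, but we do not identify them. We do not know whether the dimension $15$ is optimal.

Section \ref{sec:prel} collects estimates on the potential of the ball, and Section \ref{sec:ex} deals with existence. Theorem \ref{thm:main} is proved in Section \ref{sec:fail}, the strong isoperimetric inequality in Section \ref{sec:FJ}, and Theorem \ref{thm:shell} in Section \ref{sec:rig}.

\section{Preliminary notions and results}\label{sec:prel}
We denote by $E^*$ the centered ball with the same volume as $E$. We use three classical facts:
\begin{itemize}
\item the isoperimetric inequality $P_s(E)\ge P_s(E^*)$, with equality only for balls (see \cite{FS} for $s<1$);
\item the Riesz inequality $I(E,F)\le I(E^*,F^*)$, which for $E=F$ is strict unless $E$ is a ball \cite{LL};
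\item the positive definiteness of the kernel $|x|^{-\alpha}$ \cite{LL}.
\end{itemize}

The potential $v(x):=\int_B|x-y|^{-\alpha}dy$ is radial and strictly decreasing. We write $v(r)$ for its value at $|x|=r$. If $|x|=r<1$, let $\ell(\theta)$ be the distance from $x$ to $\partial B$ in the direction $\theta\in\mathbb S^{n-1}$. For $q\ge0$, let $M_r(q)$ be the mean of $\ell^q$ over the sphere, and let $M(q)$ be the mean of $M_{|x|}(q)$ over $B$. Polar coordinates give
\begin{equation}\label{polar}
v(0)=\frac{n\omega_n}{p},\qquad v(r)=v(0)M_r(p),\qquad V(B)=\omega_nv(0)M(p).
\end{equation}
By H\"older's inequality, $M_r$ and $M$ are log-convex in $q$. They equal $1$ at $q=0$ and at $q=n$. Finally, $\mu(r)$ denotes the mean of $v/v(0)$ over $B_r$, so that $\mu(r)\ge M_r(p)$.

\begin{Lemma}\label{lem:pot}
The following properties hold.
\begin{itemize}
\item[(i)] $M_r(p)\ge(1-r^2)^{p/2}$, $M_r(2)=1-\frac{n-2}nr^2$ and $M(2)=\frac4{n+2}$.
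\item[(ii)] $M_r(p)\le e^{-\kappa r^2/6}$ for $r\le\frac12$, and $M(p)\le2e^{-\kappa/24}$.
\item[(iii)] If $p\ge2$, $0<\rho\le\frac12$ and $r\ge\rho$, then
\[
|v(r)-v(1)|\le6n\,v(0)\,e^{-\kappa\rho^2/6}\,|1-1/r|.
\]
\item[(iv)] As $\kappa\to\infty$, $\mu(\tau/\sqrt\kappa)\to e^{-\tau^2/2}$, uniformly for bounded $\tau>0$.
\end{itemize}
\end{Lemma}

\begin{proof}
With $\xi=\theta\cdot x/r$ we have
\[
\ell=-r\xi+\sqrt{1-r^2+r^2\xi^2}=\sqrt{1-r^2}\,e^{-\zeta},\qquad \sinh\zeta=\frac{r\xi}{\sqrt{1-r^2}}.
\]
Denote spherical means by $\langle\cdot\rangle$. By symmetry, $M_r(q)=(1-r^2)^{q/2}\langle\cosh q\zeta\rangle$. Since $\langle\xi^2\rangle=1/n$, this gives (i).

From $\langle\xi^{2j}\rangle\le(2j-1)!!/n^j$ we get $\langle\cosh t\xi\rangle\le e^{t^2/2n}$. As $|\zeta|\le|\sinh\zeta|$, for $r\le1/2$ we obtain
\[
M_r(n/2)\le(1-r^2)^{n/4}\exp\frac{nr^2}{8(1-r^2)}\le e^{-nr^2/12}.
\]
By log-convexity, $M_r(p)\le M_r(n/2)^{2\min\{\alpha,p\}/n}\le e^{-\kappa r^2/6}$. Also $M(p)\le2^{-n}+M_{1/2}(p)$, because $v$ is decreasing. This proves (ii).

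For (iii), note that $|\nabla v|$ is at most $\alpha$ times the potential of $B$ with exponent $\alpha+1$. That potential is decreasing, its value at the origin is at most $2v(0)$, and its parameter $\kappa$ is at least the original one minus $1$. By (ii), $|v'|\le3nv(0)e^{-\kappa\rho^2/6}$ on $[\rho,\infty)$. If $r\le2$, we conclude from $|r-1|\le2|1-1/r|$. If $r\ge2$, we use $|v(r)-v(1)|\le v(\rho)$ and $1-1/r\ge1/2$.

For (iv), $v$ is analytic in $B$, and for $j\ge1$ the number $\Delta^jv(0)$ is the flux of $\nabla\Delta^{j-1}|y|^{-\alpha}$ through $\partial B$. This yields the classical hypergeometric expansion
\[
\frac{v(r)}{v(0)}=\sum_{j\ge0}\frac{r^{2j}}{j!}\prod_{i=0}^{j-1}\frac{(\alpha+2i)(2i-p)}{2(n+2i)},\qquad r<1.
\]
The $i$-th factor is at most $\kappa/2+i$ in absolute value. Divided by $\kappa$, it tends to $-1/2$ as $\kappa\to\infty$. By dominated convergence, $v(\tau/\sqrt\kappa)/v(0)\to e^{-\tau^2/2}$ locally uniformly. The same holds for $\mu$, since $n\to\infty$ and so the volume of a ball concentrates at its boundary.
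\end{proof}

For the shell $A_r:=B\setminus B_r$ we have
\begin{equation}\label{shell}
P_s(A_r)\le(1+r^{n-s})P_s(B),\qquad V(A_r)=\Big(1-2r^n\frac{\mu(r)}{M(p)}+r^{n+p}\Big)V(B).
\end{equation}
The first relation is an equality when $s=1$.

\section{Existence of minimizers}\label{sec:ex}
Let $e(\sigma):=\inf\{\E_\gamma(E):|E|=\sigma\omega_n\}$. We use the existence of generalized minimizers, proved in \cite{NP} for $s=1$ and in \cite{NO} for $s<1$. It states that $e(\sigma)$ equals the infimum of $\sum_k\E_\gamma(E_k)$ over finite or countable families with $\sum_k|E_k|=\sigma\omega_n$, and that this second infimum is attained.

The next argument is that of Frank and Nam \cite{FN}. We repeat it because we need it for all $s$ and slightly beyond $\gamma_*$.

\begin{Proposition}\label{prop:ex}
Problem \eqref{prob} has a minimizer whenever $e(1)<\E_{\gamma_*}(B)$. In particular, it has one for every $\gamma<\gamma_*$.
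\end{Proposition}

\begin{proof}
Set $a=1-s/n\in(0,1)$, $b=1+p/n\in(1,2)$ and $\psi_q(\sigma)=\sigma^q+(1-\sigma)^q-1$. We claim that
\[
f:=\psi_a+c_*\psi_b\ge0\qquad\text{on }[0,1].
\]
By symmetry we work on $[0,1/2]$. We have $f(0)=f(1/2)=f'(1/2)=0$. With $u_q=\sigma^{-q}+(1-\sigma)^{-q}$,
\[
f''=-a(1-a)u_{2-a}+c_*b(b-1)u_{2-b}.
\]
For $x=\sigma/(1-\sigma)\in(0,1)$, the quantity $-(\log u_q)'=\frac q\sigma\,\frac{1-x^{q+1}}{1+x^q}$ increases with $q>0$. Hence $u_{2-b}/u_{2-a}$ is increasing. So $f$ is concave on some interval $[0,\sigma_0]$ and convex on $[\sigma_0,1/2]$. It is nonnegative on the second interval, and therefore also on the first.

Let $|F|=\sigma\omega_n$ with $\sigma\in(0,1)$, and put $G=\sigma^{-1/n}F$. By the isoperimetric inequality,
\[
\E_\gamma(F)=\sigma^b\E_\gamma(G)+(\sigma^a-\sigma^b)P_s(G)\ge\sigma^be(1)+(\sigma^a-\sigma^b)P_s(B).
\]
Since $\psi_b<0$ on $(0,1)$ and $\E_{\gamma_*}(B)=(1+c_*)P_s(B)$, we get
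\begin{align*}
e(\sigma)+e(1-\sigma)-e(1)&\ge\psi_aP_s(B)+\psi_b\big(e(1)-P_s(B)\big)\\
&\ge|\psi_b|\big(\E_{\gamma_*}(B)-e(1)\big)>0 .
\end{align*}
A generalized minimizer with a component of volume $\sigma\omega_n$, $0<\sigma<1$, would have energy at least $e(\sigma)+e(1-\sigma)$. This is impossible, so it consists of a single set.
\end{proof}

\section{Failure of the minimality of the ball and proof of Theorem \ref{thm:main}}\label{sec:fail}
Suppose that $|S|=\omega_n$ and $\E_\gamma(S)<\E_\gamma(B)$. Then $V(S)<V(B)$, by the isoperimetric inequality. So $S$ also beats $B$ for all larger values of $\gamma$.

We begin with the Coulomb energy.

\begin{Proposition}\label{prop:coulomb}
If $s=1$, $\alpha=n-2$ and $n\ge15$, then $\E_{\gamma_*}(S_{1/2})<\E_{\gamma_*}(B)$.
\end{Proposition}

\begin{proof}
Let $\eee=2^{-n}$. By Lemma \ref{lem:pot}(i), $\mu(r)=1-\frac{n-2}{n+2}r^2$. From \eqref{shell} and Bernoulli's inequality,
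\begin{align*}
\frac{P(S_{1/2})}{P(B)}&=\frac{1+2\eee}{(1-\eee)^{1-1/n}}\le1+\Big(3-\frac1n+4\eee\Big)\eee,\\
\frac{V(S_{1/2})}{V(B)}&=\frac{1-(1+\frac{3n}8)\eee}{(1-\eee)^{1+2/n}}\le1-\Big(\frac{3n}8-\frac2n\Big)\eee .
\end{align*}
It therefore suffices that
\begin{equation}\label{coul}
c_*\Big(\frac{3n}8-\frac2n\Big)>3-\frac1n+4\eee .
\end{equation}
With $q=2^{1/n}$ we have $c_*=q^2/(q+1)$, which is a convex function of $q$. Hence
\[
c_*\ge\frac12+\frac34(q-1)\ge\frac12+\frac{3\log2}{4n},
\]
and \eqref{coul} follows from
\[
\frac{3n}{16}+\frac{9\log2}{32}-\frac{3\log2}{2n^2}>3+2^{2-n}.
\]
For $n=15$ the left side exceeds $3.002$ and the right side is below $3.001$. The left side increases with $n$, and the right side decreases.
\end{proof}

The same computation shows that, as $n\to\infty$, the ball is already beaten at $\gamma=(16+o(1))\gamma_*/n$.

For general exponents we compare energies per unit volume, as in \cite{FL,BMP}. Let
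\begin{equation}\label{gamma0}
\gamma_0:=\frac sp\,\frac{P_s(B)}{V(B)}.
\end{equation}
Then $\gamma_0<\gamma_*$, because $2^{s/n}-1>\frac sn\log2$ and $1-2^{-p/n}<\frac pn\log2$.

\begin{Proposition}\label{prop:general}
Under assumption \textup{(ii)} of Theorem \ref{thm:main}, there is $r\in(0,1)$ such that $\E_{\gamma_0}(S_r)<\E_{\gamma_0}(B)$.
\end{Proposition}

\begin{proof}
We claim that it is enough to find $r$ with
\begin{equation}\label{crit}
\frac{2s}p\Big(\frac{(1-r^2)^{p/2}}{M(p)}-1\Big)>1+\frac1r .
\end{equation}
Indeed, \eqref{crit}, \eqref{shell} and Lemma \ref{lem:pot}(i) give $\E_{\gamma_0}(A_r)<(1-r^n)\E_{\gamma_0}(B)$. On the other hand, for every $R>0$,
\[
R^{-n}\E_{\gamma_0}(B_R)=\Big(R^{-s}+\frac spR^p\Big)P_s(B)\ge\E_{\gamma_0}(B).
\]
Taking $R^n=1-r^n$, we find $\E_{\gamma_0}(A_r)<\E_{\gamma_0}(B_R)$. After scaling, $S_r$ beats $B$ for $\gamma=\gamma_0R^{p+s}$, and hence for $\gamma_0$.

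If $p\le2$, take $r=1/2$. By log-convexity, $M(p)\le M(2)^{p/2}$. So the left side of \eqref{crit} is at least $s\log\frac{3(n+2)}{16}$, which exceeds $3$ for large $n$.

If $p>2$, take $r=p^{-1/2}$, so that $(1-r^2)^{p/2}\ge1/2$. Then \eqref{crit} holds as soon as $p^{3/2}M(p)<s/3$. We check this for large $n$ in two cases.
\begin{itemize}
\item If $2<p\le\sqrt n$, log-convexity and Lemma \ref{lem:pot} give
\[
M(p)\le\max\{M(2),M(n/2)\}\le4/n .
\]
Hence $p^{3/2}M(p)\le4n^{-1/4}$.
\item If $p>\sqrt n$, then $\kappa\ge50\log n$. Lemma \ref{lem:pot}(ii) gives $p^{3/2}M(p)\le2n^{-1/2}$.\qedhere
\end{itemize}
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
In both cases there is a shell $S$ with $\E_{\gamma_*}(S)<\E_{\gamma_*}(B)$. By continuity, for $\gamma$ close to $\gamma_*$ we have
\[
\E_\gamma(S)<\min\{\E_\gamma(B),\E_{\gamma_*}(B)\}.
\]
Thus the ball is not a minimizer, and a minimizer exists by Proposition \ref{prop:ex}.
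\end{proof}

\section{A strong quantitative isoperimetric inequality with polynomial constant}\label{sec:FJ}
From now on $s=1$. For $|E|=\omega_n$ we write $D(E):=P(E)-P(B)$.

The proof of \eqref{FJ} in \cite{FJ} does not give an explicit constant. We obtain one by the mass transportation method of Figalli, Maggi and Pratelli \cite{FMP}, applied to truncated quadratic quantities. Any polynomial bound would serve our purpose, and we make no attempt to optimize it.

\begin{Proposition}\label{prop:FJ}
There is an absolute constant $C_0$ such that, for every set $E\subset\R^n$ of finite perimeter with $|E|=\omega_n$, there is $y\in\R^n$ with
\begin{equation}\label{FJn}
\int_{E\Delta B(y)}\Big|1-\frac1{|x-y|}\Big|\,dx\le C_0\,n\,D(E).
\end{equation}
\end{Proposition}

Any such point $y$ will be called a \emph{center} of $E$.

\begin{proof}
We may assume $D:=D(E)>0$. Below, $C$ denotes absolute constants, $\nu$ is the outer normal on $\partial^*E$, $\|\cdot\|$ is the operator norm, and $N(t):=\min\{t,t^2\}$.

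\emph{Step 1: the transport map.} By the Brenier--McCann theorem \cite{Br,Mc}, there is a convex $1$-Lipschitz function $\phi$ on $\R^n$ with $\det\nabla^2\phi=1$ a.e.\ in $E$. Here $\nabla^2\phi$ is the absolutely continuous part of the Hessian. Let $T$ be the gradient of a standard mollification of $\phi$. Then $T$ is smooth and Lipschitz, $|T|\le1$, and $\nabla T$ is symmetric and nonnegative. As the mollification parameter tends to $0$, $\det\nabla T\to1$ a.e.\ in $E$. Since $P(B)=n|E|$,
\[
D=\int_{\partial^*E}(1-T\cdot\nu)\,d\Ha+\int_E(\dive T-n)\,dx .
\]

Put $h:=\|\nabla T-\mathrm{Id}\|$. For $\lambda>0$ one has $N(|\lambda-1|)\le4(\lambda-1-\log\lambda)$. Also $h\le\dive T+1$. Therefore
\[
N(h)-4(\dive T-n)\le\min\{-4\log\det\nabla T,\ 4n+1\}.
\]
By dominated convergence, we can fix the mollification so that
\begin{equation}\label{step1}
\int_{\partial^*E}(1-T\cdot\nu)\,d\Ha+\frac14\int_EN(h)\,dx\le2D .
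\end{equation}

\emph{Step 2: a Poincar\'e-type inequality.} Let $g:\R^n\to[0,1]$ be Lipschitz, with $|E\cap\{g>0\}|\le\omega_n/2$. We claim that
\begin{equation}\label{poinc}
\int_Eg\,dx\le2D+3\int_E|\nabla g|\,dx .
\end{equation}
Let $A=E\cap\{g>t\}$ and $\sigma=|A|/\omega_n\le1/2$, and denote by $E^{(1)}$ the set of points of density one of $E$. For a.e.\ $t\in(0,1)$, the isoperimetric inequality gives
\begin{align*}
P(E)+2\Ha\big(E^{(1)}\cap\partial^*\{g>t\}\big)&=P(A)+P(E\setminus A)\\
&\ge n\omega_n\big(\sigma^{1-1/n}+1-\sigma\big)\ge P(B)+|A|\log2 .
\end{align*}
Integrating in $t$ and using the coarea formula, we obtain \eqref{poinc}.

Choose $y$ so that $y_i$ is a median of $x_i-T_i(x)$ on $E$ for each $i$. Apply \eqref{poinc} to the $2n$ functions
\[
g=\min\big\{(T_i-x_i+y_i)_\pm^2,\,1\big\}.
\]
Each satisfies $|\nabla g|\le2\sqrt g\,h\le g/6+6N(h)$. So $\int_Eg\le CD$ by \eqref{step1}. Summing over these functions,
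\begin{equation}\label{step2}
\int_EG\,dx\le CnD,\qquad\text{where }G:=\min\{|T-(x-y)|^2,1\}.
\end{equation}

\emph{Step 3: passing to the boundary.} We have $|\nabla G|\le G+2N(h)$ and $G\dive T\le nG(1+h)\le n(2G+N(h))$. By the divergence theorem, \eqref{step1} and \eqref{step2},
\[
\int_{\partial^*E}G\,d\Ha=\int_{\partial^*E}G(1-T\cdot\nu)\,d\Ha+\int_E\dive(GT)\,dx\le Cn^2D .
\]

Let $X=(x-y)/|x-y|$. Then $|T-X|\le2|T-(x-y)|+1-|T|$ and $1-|T|\le|\nu-T|$. As $|\nu-X|\le2$ in any case, it follows that $|\nu-X|\le2|\nu-T|+2\sqrt G$. Since $|\nu-T|^2\le2(1-T\cdot\nu)$, we get
\[
1-\nu\cdot X\le8(1-T\cdot\nu)+4G .
\]
Finally, $\dive X=(n-1)/|x-y|$ and $|E|=|B|$, so
\[
D+(n-1)\int_{E\Delta B(y)}\Big|1-\frac1{|x-y|}\Big|\,dx=\int_{\partial^*E}(1-\nu\cdot X)\,d\Ha\le Cn^2D .\qedhere
\]
\end{proof}

\section{Rigidity of spherical shells and proof of Theorem \ref{thm:shell}}\label{sec:rig}
We fix
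\[
\rho:=\frac1{100},\qquad c:=\frac{\rho^2}{12},\qquad\Gamma:=\gamma v(0).
\]
Thus $\gamma\le\gamma_2$ means $\Gamma\le e^{c\kappa}$. We assume $\kappa\ge K\log n$, where $K$ is a large absolute constant. Since $\kappa\le n/4$, this forces $n$ to be as large as we wish, and we use this without further mention.

If $\Gamma\le2e^{c\kappa}$, then $\Gamma e^{-\kappa\rho^2/6}\le n^{-3}$. Lemma \ref{lem:pot} then gives
\begin{equation}\label{small}
\gamma v(r)\le n^{-3},\qquad\gamma|v(r)-v(1)|\le6n^{-2}|1-1/r|\qquad\text{for }r\ge\rho .
\end{equation}

\begin{Lemma}\label{lem:key}
Let $\Gamma\le2e^{c\kappa}$. Let $E$ have finite perimeter and volume $\omega_n$, and let $y$ be a center of $E$.
\begin{itemize}
\item[(i)] We have $\E_\gamma(E)-\E_\gamma(B)\ge\frac34D(E)-2\Gamma\,|B_\rho(y)\setminus E|$.
\item[(ii)] If $\Gamma\le n^{-3}$, then $\E_\gamma(E)-\E_\gamma(B)\ge\frac12D(E)$.
\item[(iii)] If $D(E)\le50^{-n}\omega_n$, then
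\[
|B_{1/2}(y)\setminus E|\le40^{-n}\omega_n,\qquad|E\Delta B(y)|\le6^{-n}\omega_n .
\]
\end{itemize}
\end{Lemma}

\begin{proof}
We may take $y=0$. As in \cite{J}, positive definiteness gives $V(E)\ge2\int_Ev-V(B)$. Since $|E|=|B|$ and $v$ is decreasing, \eqref{small} and \eqref{FJn} yield
\[
\gamma\big(V(B)-V(E)\big)\le2\gamma\int_{E\Delta B}|v-v(1)|\,dx\le\frac{12C_0}nD(E)+2\Gamma|B_\rho\setminus E| .
\]
This proves (i).

By \eqref{FJn}, $|B_{1/2}\setminus E|\le C_0nD(E)$. This gives (ii) and the first bound in (iii). For the second bound let $t=7^{-n}$. The annulus where $|1-1/|x||<t$ has volume at most $3nt\omega_n$. Hence
\[
|E\Delta B|\le3nt\omega_n+\frac{C_0nD(E)}t\le6^{-n}\omega_n .\qedhere
\]
\end{proof}

The next lemma separates the cavity from the exterior. Its proof is the standard differential inequality behind density estimates.

\begin{Lemma}\label{lem:annulus}
Let $\gamma\le\gamma_2$, and let $E$ be a minimizer of \eqref{prob} with center $0$. Then $D(E)\le50^{-n}\omega_n$, and $E$ contains the annulus $\{1/5<|x|<3/10\}$ up to a null set.
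\end{Lemma}

\begin{proof}
By minimality and Lemma \ref{lem:key}(i), $D(E)\le3\Gamma\rho^n\omega_n\le50^{-n}\omega_n$. So Lemma \ref{lem:key}(iii) applies to $E$. For $0<t\le1/5$ set
\[
Z_t:=\big\{\,\big||x|-\tfrac14\big|<t\big\},\qquad m(t):=|Z_t\setminus E|,\qquad R(t):=\big(m(t)/\omega_n\big)^{1/n}.
\]
Since $Z_t\subset B_{1/2}\setminus B_\rho$, we have $R(t)\le1/40$.

Let $E'=E\cup Z_t$. Shrinking $E'$ to volume $\omega_n$ decreases both terms of the energy. Hence $\E_\gamma(E)\le\E_\gamma(E')$. For $x\in Z_t$, using \eqref{small} and $\gamma\omega_n\le\Gamma$,
\[
\gamma\int_{E'}\frac{dz}{|x-z|^\alpha}\le\gamma v(x)+\gamma2^\alpha|E\setminus B|\le n^{-3}+\Gamma3^{-n}\le\frac12 .
\]
Thus $\gamma(V(E')-V(E))\le m(t)$, and so $P(E)\le P(E')+m(t)$.

For a.e.\ $t$ we have $P(E')+P(Z_t\setminus E)=P(E)+2m'(t)$. By the isoperimetric inequality,
\[
n\omega_nR^{n-1}\le P(Z_t\setminus E)\le2m'+m .
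\]
Therefore $R'\ge\frac12-\frac R{2n}\ge\frac14$ a.e.\ on $\{m>0\}$. If $m(1/20)>0$, this gives $R(1/5)\ge3/80>1/40$, a contradiction. Hence $m(1/20)=0$.
\end{proof}

\begin{Proposition}\label{prop:rig}
If $\gamma\le\gamma_2$, every minimizer of \eqref{prob} is a translate of $B$ or of a shell $S_r$ with $r\le1/5$.
\end{Proposition}

\begin{proof}
Let $E$ be a minimizer with center $0$, and set
\[
F:=B_{1/5}\setminus E,\qquad\Omega:=E\cup B_{1/5}.
\]
By Lemma \ref{lem:annulus}, $\Omega\supset B_{3/10}$ and $P(E)=P(\Omega)+P(F)$. Consequently
\begin{equation}\label{split}
\E_\gamma(E)=\E_\gamma(\Omega)+\E_\gamma(F)-2\gamma I(F,\Omega).
\end{equation}
The same identity holds for $\Omega^*\setminus F^*$, which has volume $\omega_n$. We compare the three terms one at a time.

\emph{The outer set.} Write $\Omega^*=B_R$, so that $1\le R^n\le1+5^{-n}$. Let $\widetilde\Omega=\Omega/R$, and let $y$ be a center of $\widetilde\Omega$. Since $P(\widetilde\Omega)\le P(E)$, Lemma \ref{lem:key}(iii) gives $|\widetilde\Omega\Delta B(y)|\le6^{-n}\omega_n$. Also
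\[
|\widetilde\Omega\Delta B_{1/R}|\le|\Omega\Delta B|\le|E\Delta B|\le6^{-n}\omega_n .
\]
It follows that $|B\cap B(y)|\ge\omega_n/2$. As $B\cap B(y)$ lies in a ball of radius $(1-|y|^2/4)^{1/2}$, we get $|y|^2\le8(\log2)/n$. Hence $B_\rho(y)\subset\widetilde\Omega$.

Now apply Lemma \ref{lem:key}(i) to $\widetilde\Omega$, with coupling $\gamma R^{p+1}\le2\gamma_2$. Scaling back,
\[
\E_\gamma(\Omega)-\E_\gamma(\Omega^*)\ge\tfrac34\big(P(\Omega)-P(\Omega^*)\big).
\]

\emph{The cavity.} Suppose $|F|>0$, and write $F^*=B_t$ with $t\le1/5$. Since $p\ge\kappa$, we have $\Gamma t^{p+1}\le e^{c\kappa}5^{-\kappa}\le n^{-3}$. Apply Lemma \ref{lem:key}(ii) to $F/t$, with coupling $\gamma t^{p+1}$. This gives
\[
\E_\gamma(F)-\E_\gamma(F^*)\ge\tfrac12\big(P(F)-P(F^*)\big).
\]

\emph{The interaction.} By the Riesz inequality, $I(F,\Omega)\le I(F^*,\Omega^*)$.

Inserting these three estimates in \eqref{split}, we obtain $\E_\gamma(E)\ge\E_\gamma(\Omega^*\setminus F^*)$. By minimality, equality holds. So $\Omega$ is a ball, $F$ is a ball or is null, and $I(F,\Omega)=I(F^*,\Omega^*)$. Since $v$ is strictly decreasing, the last equality forces the two balls to be concentric.
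\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:shell}]
Let
\[
Q(r):=\frac{V(B)-V(S_r)}{P(S_r)-P(B)}>0 .
\]
By \eqref{shell}, $Q$ is continuous and tends to $0$ as $r\to0$ and as $r\to1$. So $\gamma_1=1/\max Q$ is well defined.

For $0<r\le1/5$, \eqref{polar}, \eqref{shell} and Lemma \ref{lem:pot}(ii) give, with absolute implied constants,
\begin{align*}
P(S_r)-P(B)&=n\omega_nr^n\Big(\frac1r+1-\frac1n\Big)\big(1+O(5^{-n})\big),\\
V(B)-V(S_r)&=2\omega_nr^nv(0)\big(\mu(r)+O(e^{-\kappa/24})\big).
\end{align*}
Put $r=\tau/\sqrt\kappa$. Lemma \ref{lem:pot}(ii) yields $\mu(r)\le2^{-n}+e^{-\tau^2/24}$. Together with Lemma \ref{lem:pot}(iv), this shows that
\begin{equation}\label{Qlim}
\frac{n\sqrt\kappa}{2v(0)}\,Q\Big(\frac\tau{\sqrt\kappa}\Big)=\tau e^{-\tau^2/2}+o(1)\qquad\text{as }n\to\infty,
\end{equation}
uniformly for $0<\tau\le\sqrt\kappa/5$.

Taking $\tau=1$, we find $\gamma_1v(0)\le n^2<e^{c\kappa}$, that is, $\gamma_1<\gamma_2$. By \eqref{gamma0}, \eqref{polar} and Lemma \ref{lem:pot}(ii),
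\[
\gamma_*v(0)>\gamma_0v(0)=\frac n{pM(p)}\ge\frac12e^{\kappa/24}>e^{c\kappa}.
\]
Hence $\gamma_2<\gamma_*$, and Proposition \ref{prop:ex} provides minimizers for every $\gamma\le\gamma_2$.

By Proposition \ref{prop:rig}, these minimizers are balls or shells with $r\le1/5$. The difference $\E_\gamma(S_r)-\E_\gamma(B)$ has the sign of $1-\gamma Q(r)$. This proves (i), (ii) and (iii). In particular, all maximum points of $Q$ lie in $(0,1/5]$. The function $\tau e^{-\tau^2/2}$ attains its maximum $e^{-1/2}$ only at $\tau=1$. So \eqref{asy} follows from \eqref{Qlim} and $v(0)=n\omega_n/p$.
\end{proof}

\begin{Remark}
The proof gives $\gamma_1/\gamma_*\le2n^2e^{-\kappa/24}$. Thus, when $\alpha/n$ stays in a compact subset of $(0,1)$, the true threshold for the minimality of the ball is exponentially smaller in $n$ than the conjectured one.
\end{Remark}

\end{document}
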